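\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[capitalise]{cleveref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathop{\mathbf{E}}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\avg}{\mathrm{Avg}}
\newcommand{\view}{\mathrm{view}}
\newcommand{\key}{\mathrm{Key}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Superpolynomial Quantum Advantage for Learning\\ from Independent Samples with Bounded Memory}
\author{Claude}
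\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a learning problem on which a quantum algorithm with small memory is superpolynomially faster than every classical algorithm, even one with exponentially larger memory. The learner reads independent samples from one fixed distribution, each a classical string of $\polylog(T)$ bits, and decides which of two families contains the distribution. A quantum algorithm with $\polylog(T)$ qubits solves the problem with $T$ samples and $T\cdot\polylog(T)$ gates, without intermediate measurements. Every classical algorithm with $T^c$ bits of memory, for an absolute constant $c>0$, needs $T^{\Omega(\log T/\log\log T)}$ samples. The lower bound is unconditional and places no restriction on computation.

Girish, Raz and Zhan proved that unital quantum learning algorithms of this size can be simulated classically with quasi-polynomially many samples. Our result shows that a quasi-polynomial overhead is necessary. The recent superpolynomial separations of Zhao et al.\ use data that changes over time, whereas our distribution never changes.

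The proof shows how to compose memory-sample lower bounds for noisy parity learning through many layers, so that the costs of the layers multiply.
\end{abstract}

\section{Introduction}

A quantum computer with few qubits cannot store a large data set, but it can examine the data one sample at a time. Can such a device learn something that a much larger classical computer cannot learn in reasonable time? The standard setting for this question is online learning with bounded memory~\cite{Sha14,SVW16,Raz16}. The learner receives independent samples from an unknown distribution, and keeps a bounded amount of information from one sample to the next.

Girish, Raz and Zhan~\cite{GRZ21} compared quantum and classical algorithms in this setting. They proved that a unital quantum algorithm with $S$ qubits and $T$ samples can be simulated classically with $O(S^2+\log^2T)$ bits and $2^{O(S^2+\log^2T)}$ samples. For $S=\polylog(T)$ the overhead is quasi-polynomial. To our knowledge, it was not known whether any superpolynomial overhead is necessary when the samples are short enough to fit in memory.

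Our main result, \cref{thm:main}, shows that it is. For infinitely many $T$ we construct two families of distributions over strings of $O(\log^6T)$ bits such that:
\begin{itemize}
\item A unitary quantum algorithm with $O(\log^8T)$ qubits distinguishes the families with $T$ samples and $T\cdot\polylog(T)$ gates.
\item Every classical algorithm that distinguishes them with $T^{1/192}$ bits of memory needs
\[T^{\Omega(\log T/\log\log T)}\]
samples, and hence at least that much time.
\end{itemize}
The classical algorithm may be randomized and non-uniform, and may compute arbitrarily on each sample. We have not tried to optimize the exponents.

\subsubsection*{The Cost of Classical Simulation}

Together with the simulation in~\cite{GRZ21}, \cref{thm:main} determines the order of the largest possible advantage in this regime. For unital algorithms with $\polylog(T)$ qubits, a classical algorithm with $\polylog(T)$ bits always exists with quasi-polynomially many samples, and sometimes cannot do with fewer. The need for quasi-polynomially many samples persists when the classical memory grows to $T^{\Omega(1)}$ bits. In terms of $S$, every general simulation with small memory must lose a factor of $2^{S^{\Omega(1)}}$ in the number of samples (\cref{cor:sim}).

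\subsubsection*{Quantum Memory for Classical Examples}

Liu, Raz and Zhan~\cite{LRZ23} asked whether a small quantum memory can replace a large classical memory in a classical learning task. They showed that it cannot for parity learning and many related tasks. Our problem is one where it can. Its samples are uniformly random labeled examples of a Boolean function with random classification noise, and the goal is to predict one specified value of the function. A classical algorithm with $\poly(T)$ memory solves it in $\poly(T)$ time, so the advantage comes entirely from the memory.

\subsubsection*{What Remains Open}

It is asked in~\cite{GRZ21} whether $\poly(2^ST)$ time and $O(S+\log T)$ space always suffice for classical simulation. They prove that this is equivalent to $\mathsf{promiseBQ_UL}=\mathsf{promiseBPL}$. We do not settle that question, since $2^S$ exceeds our lower bound. We also do not know whether the gap in the number of samples can be exponential, for short samples, when the quantum algorithm has $T^{\Omega(1)}$ qubits.

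\subsection{Techniques}

Suppose that the samples were random entries of a table of polynomial size. A classical learner could then read any entry it likes by waiting for it. A superpolynomial lower bound would be a lower bound for general branching programs, far beyond known methods. We therefore make most of the data inaccessible.

Our problem has $D$ layers of $N$ nodes, above a public bottom layer. Each node has a short \emph{key} and a long \emph{message}. A sample is a very noisy copy of a message bit, masked by a random parity of the key. A learner who knows the key can recover the message by averaging. A learner who does not faces an instance of noisy parity learning. The keys of each layer are the periods of instances of Simon's problem~\cite{Sim97}, whose truth tables are spread over the messages of the layer below.

The quantum algorithm turns the samples into an oracle that reads a message bit when given the right key, by a variant of quantum oracle sketching~\cite{ZZN26}. It computes a key by Simon's algorithm, recomputing the keys of the layer below in superposition. This costs a factor of $\polylog(N)$ per layer. A classical algorithm has to visit $N^{\Omega(1)}$ nodes of the layer below, more than it can remember, and so should pay a factor of $N^{\Omega(1)}$ per layer. We take $D=\Theta(\log N/\log\log N)$.

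The difficulty is that a learner does not make queries. It can store a sample, compute the one parity that unmasks it much later, and never hold a key. We handle this in three steps.
\begin{itemize}
\item We attach a monitor to the learner, which declares a node \emph{open} when its key becomes guessable. Nodes of layer $t$ are closed again every $K^t$ steps, where $K=N^{1/8}$.
\item We show that over such a window, the samples from closed nodes in layers $t$ and above can be replaced by noise (\cref{lem:window}).
\item Once these samples are replaced, the monitored learner is a decision tree. A compression argument shows that it opens few nodes in the next layer (\cref{lem:overflow}).
\end{itemize}

The second step is the heart of the proof. Stored samples do leak information, so the error of the replacement is inverse polynomial and not negligible. Summing it over superpolynomially many windows would give nothing. We instead give each layer a switch that turns its closed samples into noise, and bound all the mixed differences of the transition probabilities in these switches. A difference in $m$ switches has relative size at most $N^{-m}$. The bounds for $m+1$ switches at one time scale give the bounds for $m$ switches at the next, with room to spare, so the error does not grow. The base estimate (\cref{lem:lock}) extends the high-moment method of~\cite{Raz17,GRT18,GKLR21} to these signed quantities.

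\subsection{Related Work}

The closest work is by Zhao, Zlokapa, Neven, Babbush, Preskill, McClean and Huang~\cite{ZZN26}, who introduced quantum oracle sketching. They prove that $\polylog(N)$ qubits and $\widetilde O(N)$ samples solve tasks for which $N^{0.99}$ classical bits do not suffice with that many samples. They also prove superpolynomial sample lower bounds for \emph{dynamic} tasks, in which the data is refreshed every $\widetilde O(N)$ samples. Their memory exponent is much better than ours, and their tasks are more natural. Our bound holds for independent samples from a distribution that the learner may keep sampling.

Exponential space advantages on ordered streams go back to~\cite{LeG06,GKK08}. Bouland, Ding and Jain~\cite{BDJ26} recently obtained one for a search problem on a single pass over a randomly ordered table. Voronova~\cite{Vor26} obtained one in random order for a problem with online outputs. Malavolta and Mour~\cite{MM25} gave interactive tests of quantumness that are sound against bounded classical memory.

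Several of our ingredients have earlier sources. Recursion on a query separation is from Bernstein and Vazirani~\cite{BV97}. The multiplicative cost of recomputation, and its analysis by windows and compression, come from pebbling and time-space tradeoffs~\cite{LT82,BC82,DNW05}. Opening guessable keys is in the spirit of density-restoring partitions~\cite{GPW20}, which are also combined with potential functions in~\cite{BDJ26}. Garg, Kothari, Liu and Raz~\cite{GKLR21} showed that the memory needed for one instance of noisy parity learning grows as the bias shrinks.

\subsection{Paper Organization}

Section~\ref{sec:pre} defines the models and our measure of dependence on the switches. Section~\ref{sec:problem} defines the learning problem and states the main theorem. Section~\ref{sec:quantum} gives the quantum algorithm. Section~\ref{sec:lock} analyzes samples whose keys are hard to guess, and Section~\ref{sec:lower} proves the classical lower bound. The compression argument is in Appendix~\ref{app:periods}.

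\section{Preliminaries}\label{sec:pre}

Logarithms are to base $2$, and $[R]=\{1,\ldots,R\}$. Throughout, $r$ is a sufficiently large multiple of $8$, and
\[
N=2^r,\quad K=N^{1/8},\quad D=\left\lfloor\frac{r}{7\log r}\right\rfloor,\quad R=r^5,\quad n=rR=r^6,\quad \varepsilon=N^{-8}.
\]
The analysis also uses
\[
\theta=N^{-1},\qquad M=N^3,\qquad L=N^{D+1},\qquad \gamma=2^{-r^4/2},\qquad \eta=\gamma^{1/8}.
\]
All constants hidden in asymptotic notation are absolute. Note that $N^{O(D^2)}=2^{O(r^3)}$, which is much smaller than any fixed positive power of $1/\gamma$.

\subsection{Learning Algorithms}

A learning algorithm receives independent samples from an unknown distribution and outputs a bit. It \emph{distinguishes} two families $\mathcal X,\mathcal Y$ with error $\delta$ if, with probability at least $1-\delta$, it outputs $0$ on each distribution in $\mathcal X$ and $1$ on each distribution in $\mathcal Y$.

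\paragraph{Classical algorithms} An algorithm with $S$ bits has a memory state in $\{0,1\}^S$, which is initially fixed. After each sample it moves to a random state, whose distribution is an arbitrary function of the current state, the sample and the step number. The output is a function of the last state.

\paragraph{Quantum algorithms} A unitary algorithm with $S$ qubits starts in $\ket{0^S}$. After each sample it applies a unitary determined by the sample and the step number. At the end it measures one qubit. In~\cite{GRZ21} the operation depends on the sample alone; a step counter of $O(\log T)$ qubits converts our algorithms to that form.

\subsection{Flat Functions}

Let $I\subseteq\{0,\ldots,D\}$. Every $\varphi:\{0,1\}^I\to\mathbb R$ has a unique expansion
\[\varphi(\lambda)=\sum_{J\subseteq I}\varphi_J\prod_{\ell\in J}\lambda_\ell,\]
where $\varphi_\emptyset=\varphi(\zero)$ and $|\varphi_J|\le 2^{|J|}\max|\varphi|$. We use the seminorm
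\[\|\varphi\|=\sum_{J\neq\emptyset}\theta^{-|J|}|\varphi_J|.\]

\begin{definition}
A nonnegative function $\varphi$ is \emph{$\delta$-flat} if $\|\varphi\|\le\delta\varphi(\zero)$. Its \emph{defect} is $\df_\delta(\varphi)=\max\{0,\|\varphi\|-\delta\varphi(\zero)\}$.
\end{definition}

\begin{lemma}\label{lem:flat}
Let $\varphi,\psi$ be nonnegative functions.
\begin{enumerate}
\item[(a)] $\df_\delta(\varphi+\psi)\le\df_\delta(\varphi)+\df_\delta(\psi)$, and $\df_\delta(\varphi)\le\|\varphi\|\le N^{O(D)}\max\varphi$.
\item[(b)] If $\varphi$ is $\delta$-flat and $\psi$ is $\delta'$-flat, then $\varphi\psi$ is $((1+\delta)(1+\delta')-1)$-flat.
\item[(c)] For every $\lambda$, we have $|\varphi(\lambda)-\varphi(\zero)|\le\theta\|\varphi\|$ and $\varphi(\lambda)\le2\varphi(\one)+\df_1(\varphi)$.
\item[(d)] If $0<\delta\le1$ and $\varphi$ is not $2\delta$-flat, then $\max\varphi\le3\,\df_\delta(\varphi)/\delta$.
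\item[(e)] Let $\varphi^0,\varphi^1$ be the restrictions of $\varphi$ to $\lambda_\ell=0$ and $\lambda_\ell=1$. Then
\[\df_{3\theta}(\varphi^1)\le\df_\theta(\varphi^0)+\df_1(\varphi).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the definitions. For (b), we have $(\varphi\psi)_J=\sum_{J_1\cup J_2=J}\varphi_{J_1}\psi_{J_2}$ and $|J_1\cup J_2|\le|J_1|+|J_2|$. Hence $\varphi(\zero)+\|\varphi\|$ is submultiplicative.

The first inequality in (c) is immediate. With $x=\df_1(\varphi)$, it gives $\varphi(\lambda)\le(1+\theta)\varphi(\zero)+\theta x$ and $\varphi(\one)\ge(1-\theta)\varphi(\zero)-\theta x$, which imply the second. In (d), the defect $x=\df_\delta(\varphi)$ satisfies $\varphi(\zero)<x/\delta$ and $\|\varphi\|<2x$, and we apply (c).

For (e), we have $\varphi^1_J=\varphi_J+\varphi_{J\cup\{\ell\}}$. Thus $\|\varphi^1\|\le\|\varphi^0\|+\theta\|\varphi\|$ and $\varphi^1(\zero)\ge\varphi(\zero)-\theta\|\varphi\|$. Therefore
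\begin{align*}
\|\varphi^1\|-3\theta\varphi^1(\zero)&\le\|\varphi^0\|+(\theta+3\theta^2)\|\varphi\|-3\theta\varphi(\zero)\\
&\le\df_\theta(\varphi^0)+(\theta+3\theta^2)\df_1(\varphi)+(3\theta^2-\theta)\varphi(\zero),
\end{align*}
and the claim follows since $\theta\le1/3$.
\end{proof}

\section{The Learning Problem}\label{sec:problem}

A \emph{node} is a pair $u=(t,i)$, where $t\in\{0,\ldots,D\}$ is its \emph{layer} and $i\in\F_2^r$. It has a key $k_u\in\F_2^n$ and a message $\mu_u:\F_2^r\times[R]\to\F_2$. The keys of layer $0$ are zero. The other keys and the messages are chosen as follows.

Independently for each $t\in[D]$, $j\in\F_2^r$ and $\rho\in[R]$, choose a uniform \emph{period} $s_{t,j,\rho}\in\F_2^r$. Then choose a uniform function $f_{t,j,\rho}:\F_2^r\to\F_2$ subject to $f_{t,j,\rho}(i)=f_{t,j,\rho}(i+s_{t,j,\rho})$ for all $i$. Set
\[k_{(t,j)}=(s_{t,j,1},\ldots,s_{t,j,R}),\qquad\mu_{(t-1,i)}(j,\rho)=f_{t,j,\rho}(i).\]
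Finally choose a uniform bit $\beta$, and let every message bit of layer $D$ equal $\beta$.

Let the \emph{block} $B_t$ consist of the keys of layer $t$ and the messages of layer $t-1$. The \emph{secret} is $\Theta=(B_1,\ldots,B_D,\beta)$, and its $D+1$ components are independent.

\begin{definition}
An \emph{entry} is a pair $e=(u,p)$ of a node and a position $p\in\F_2^r\times[R]$. A sample from $\mathcal D_\Theta$ is a triple $(e,a,b)$, where the entry $e=(u,p)$ and the vector $a\in\F_2^n$ are uniform and independent, and
\[b=\langle a,k_u\rangle+\mu_u(p)\quad\text{with probability }\frac{1+\varepsilon}{2}.\]
Otherwise $b$ is the opposite bit.
\end{definition}

Call $\Theta$ \emph{regular} if each function $f=f_{t,j,\rho}$, with its period $s$, satisfies
\[\Big|\e_i(-1)^{f(i)+f(i+x)}\Big|\le\frac12\qquad\text{for all }x\notin\{0,s\}.\]
For fixed $x$, this expectation is an average of at least $N/4$ independent uniform signs, one for each coset of the span of $x$ and $s$. By Hoeffding's inequality the condition fails with probability at most $2e^{-N/32}$. By a union bound, $\Theta$ is regular with probability $1-o(1)$.

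Let $\mathcal X$ and $\mathcal Y$ consist of the distributions $\mathcal D_\Theta$ with $\Theta$ regular and with $\beta=0$ and $\beta=1$, respectively. Samples have $O(r^6)$ bits.

\begin{theorem}\label{thm:main}
Let $T=N^{24}$.
\begin{enumerate}
\item There is a unitary quantum algorithm with $O(\log^8T)$ qubits, $T$ samples and $T\cdot\polylog(T)$ gates that distinguishes $\mathcal X$ and $\mathcal Y$ with error $o(1)$.
\item Every classical algorithm with $K=T^{1/192}$ bits and at most $K^D=T^{\Omega(\log T/\log\log T)}$ samples outputs $\beta$ with probability at most $1/2+o(1)$, over the random secret and the samples. In particular, it does not distinguish $\mathcal X$ and $\mathcal Y$ with error $1/3$.
\end{enumerate}
\end{theorem}

Since $K^D=2^{\Omega(r^2/\log r)}$ and the quantum algorithm has $O(r^8)$ qubits, we obtain:

\begin{corollary}\label{cor:sim}
Unitary quantum learning algorithms with $S$ qubits and $T$ samples cannot in general be simulated classically with $\poly(S)\cdot T^{1/200}$ bits and $\poly(T)\cdot2^{S^{1/5}}$ samples, even when each sample has at most $S$ bits.
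\end{corollary}

\begin{remark}
The lower bound is tight for this problem up to the constant in the exponent. Given $k_u$, a majority vote over $N^{O(1)}$ samples recovers a bit of $\mu_u$ with error $2^{-N}$. A period can be found by exhaustive search with $N^{O(1)}$ such bits from the layer below. Recursion gives a classical algorithm with $\poly(r)$ bits and $N^{O(D)}$ samples. An algorithm that stores all the keys needs only $N^{O(1)}$ time.
\end{remark}

\section{The Quantum Algorithm}\label{sec:quantum}

Consider two registers holding an entry and a candidate key. Define
\[H=\sum_{e=(u,p)}(-1)^{\mu_u(p)}\ket{e,k_u}\bra{e,k_u},\qquad Z=\exp(\im\pi H/2).\]
The gate $Z$ multiplies $\ket{e,k_u}$ by $\im(-1)^{\mu_u(p)}$, and fixes $\ket{e,\kappa}$ for $\kappa\ne k_u$. We first implement it from samples, following the approach of~\cite{Cam19,ZZN26}.

\begin{lemma}\label{lem:sketch}
Each of $Z$ and $Z^{-1}$ can be implemented from $N^{22}$ samples with error $N^{-2}\poly(r)$ in diamond norm, by applying a unitary with $\poly(r)$ gates after each sample.
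\end{lemma}
\begin{proof}
Let $m=(D+1)N^2R$ be the number of entries. For a sample $z=(e,a,b)$ define
\[H_z=\sum_{\kappa\in\F_2^n}(-1)^{b+\langle a,\kappa\rangle}\ket{e,\kappa}\bra{e,\kappa}.\]
Its spectral norm is $1$. Averaging over $b$, $a$ and $e$ gives $\e H_z=(\varepsilon/m)H$. On each sample apply $\exp(\im\phi H_z)$, where $\phi=\pi m/(2\varepsilon N^{22})$. This takes an equality test, a parity and a one-qubit rotation.

For a Hermitian contraction $G$, conjugation by $\exp(\im\phi G)$ is within $2\phi^2$ in diamond norm of the map $X\mapsto X+\im\phi[G,X]$. So the channel of one step, averaged over the sample, is within $4\phi^2$ of conjugation by $\exp(\im\phi\e H_z)$. The samples are independent, so $N^{22}$ steps implement $Z$ with error $4\phi^2N^{22}=\pi^2m^2N^{-6}=N^{-2}\poly(r)$. For $Z^{-1}$ use $-\phi$.
\end{proof}

\begin{lemma}\label{lem:key}
Let $\Theta$ be regular. For each $t\le D$ there is a circuit $\key_t$ on $O(r^8)$ qubits, with at most $N$ calls to $Z^{\pm1}$ and $N\cdot\poly(r)$ other gates, that implements
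\[\ket j\ket\kappa\mapsto\ket j\ket{\kappa+k_{(t,j)}}\]
with error at most $2N^{-3/2}$ on inputs with clean workspace. The circuit does not depend on $\Theta$ except through $Z$.
\end{lemma}
\begin{proof}
Let $\key_0$ be the identity. For $t\ge1$, first suppose that $\key_{t-1}$ is exact. Given $\ket{j,\rho,i}$, compute $k_{(t-1,i)}$, apply $Z$ with the entry $((t-1,i),(j,\rho))$, and erase the key with a second call to $\key_{t-1}$. This applies the phase $(-1)^{f_{t,j,\rho}(i)}$, up to a global phase.

Apply this operation to the uniform superposition over $i$, followed by Hadamard gates. With $f=f_{t,j,\rho}$, a measurement would return a vector $y$ such that
\[\Pr[\langle y,x\rangle=1]=\frac12\Big(1-\e_i(-1)^{f(i)+f(i+x)}\Big).\]
This probability is $0$ when $x$ is the period $s$, and is at least $1/4$ for $x\notin\{0,s\}$. Prepare $16r$ such registers for each $\rho$. Except with probability $RN(3/4)^{16r}\le N^{-5}$, for every $\rho$ the vectors orthogonal to all $16r$ outcomes are exactly $0$ and $s_{t,j,\rho}$.

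The circuit $\key_t$ prepares these registers, finds the periods by reversible Gaussian elimination, adds them to $\kappa$, and reverses the preparation. It is its own inverse, and its error is at most $2N^{-5/2}$.

It makes $64n$ calls to $\key_{t-1}$ and $32n$ further calls to $Z^{\pm1}$. Hence the total number of calls to $Z^{\pm1}$ is at most $(96n)^t\le r^{7D}\le N$. With the actual circuit $\key_{t-1}$, the errors satisfy $\delta_t\le2N^{-5/2}+64n\delta_{t-1}$, so $\delta_t\le2N^{-3/2}$. Each level of the recursion uses $O(nr)$ qubits.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}, part 1]
Compute the key of a fixed node of layer $D$. Prepare a qubit in the state $(\ket0+\ket1)/\sqrt2$, and use it to control a flip of the first bit of the key. Apply $Z$ with an entry of this node, and undo the flip. The qubit is now close to $(\im(-1)^\beta\ket0+\ket1)/\sqrt2$. These two states are orthogonal, so a one-qubit gate and the final measurement reveal $\beta$.

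There are at most $N+1$ calls to $Z^{\pm1}$. Implementing them by \cref{lem:sketch} takes at most $N^{24}$ samples and adds error $o(1)$.
\end{proof}

\section{Samples with Unguessable Keys}\label{sec:lock}

We now show that a process with bounded memory barely reacts to samples whose keys are hard to guess. The lemma is stated for a general Markov chain.

Let $Y$ be a finite set with a nonnegative measure $\pi$ of total mass at most $1$, and let $I\subseteq\{0,\ldots,D\}$. Consider a chain with at most $2^M$ states and a fixed initial state, which halts after visiting at most $L$ states. Its transitions depend on a hidden value $y\in Y$ and on $\lambda\in\{0,1\}^I$. Each state $\sigma$ has an \emph{exceptional set} $Y_\sigma$ with $\pi(Y_\sigma)\le\gamma$, on which the step from $\sigma$ is arbitrary. For $y\notin Y_\sigma$ the step follows a rule of one of two types, determined by $\sigma$:
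\begin{itemize}
\item \emph{Plain.} The chain halts or moves on, with probabilities that depend only on $\sigma$.
\item \emph{Locked.} The state has an index $\ell\in I$ and functions $k:Y\to\F_2^n$ and $\mu:Y\to\F_2$, where $\pi(k=\kappa)\le\gamma$ for every $\kappa$. Put $\chi_a(y)=(-1)^{\langle a,k(y)\rangle+\mu(y)}$. The chain draws a uniform $a\in\F_2^n$, and then a bit $b$ with probability
\[\tfrac12\big(1+\lambda_\ell\,\varepsilon(-1)^b\chi_a(y)\big).\]
It halts or moves on, with probabilities that depend only on $(\sigma,a,b)$.
\end{itemize}
Assume that the functions $\chi_a$ of all locked states lie in a multiplicative group $\Xi$ of $\pm1$-valued functions on $Y$, with $|\Xi|\le2^M$.

\begin{lemma}\label{lem:lock}
Let $X(\sigma|y)$ be the expected number of visits to $\sigma$, regarded as a function of $\lambda$. Then
\[\sum_y\pi(y)\sum_\sigma\df_{N^{-2}}\big(X(\sigma|y)\big)\le N^{O(D)}\eta.\]
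\end{lemma}
\begin{proof}
Let $d=6M$ and $\theta_0=N^{-4}$, so that $\varepsilon\le\theta_0/(16d)$. We use two inequalities. First, for real $x,w$,
\begin{equation}\label{eq:moment}
\frac{(x+w)^d+(x-w)^d}{2}\le x^d+d^2x^{d-2}w^2+(2dw)^d.
\end{equation}
If $|w|\le|x|/d$, this follows from the binomial expansion, and the last term can be dropped. Otherwise $|x|+|w|\le2d|w|$.

Second, let $\e_V$ denote expectation under $\pi$ conditioned on a set $V$. At a locked state, Parseval's identity shows that every $g:Y\to[-C,C]$ satisfies
\begin{equation}\label{eq:parseval}
\e_a\big(\e\nolimits_V[g\chi_a]\big)^2=\sum_\kappa\big(\e\nolimits_V[g\,(-1)^\mu1_{k=\kappa}]\big)^2\le\frac{C^2\gamma}{\pi(V)}.
\end{equation}

\paragraph{Stopping the chain} Let $Q_i(\sigma)$ be the probability of being at $\sigma$ at time $i$, when $\lambda=\zero$ and the plain and locked rules are always followed. It does not depend on $y$. Call $(i,\sigma)$ \emph{rare} if $Q_i(\sigma)<2^{-2M}$.

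We define sets $Z_{i,\sigma}\subseteq Y$ by induction on $i$, and stop the chain at $(i,\sigma)$ when $y\in Z_{i,\sigma}$. Let $\widetilde P_i(\sigma|y)$ be the probability of being at $\sigma$ at time $i$ without having been stopped earlier, as a function of $\lambda$. For rare pairs let $Z_{i,\sigma}=Y$. Otherwise let
\[Z_{i,\sigma}=Y_\sigma\cup\{y:\widetilde P_i(\sigma|y)(\lambda)>2Q_i(\sigma)\text{ for some }\lambda\}.\]
Put $P_i(\sigma|y)=\widetilde P_i(\sigma|y)\cdot1_{y\notin Z_{i,\sigma}}$. Then $P_i\le2Q_i$, and hence $\widetilde P_i\le4Q_i$. Pairs with $Q_i(\sigma)=0$ can be ignored.

\paragraph{Stopping is unlikely} Fix $\lambda$ and a pair $(i^*,\sigma^*)$ that is not rare. Let $V$ be the set of $y$ with $\widetilde P_{i^*}(\sigma^*|y)(\lambda)>2Q_{i^*}(\sigma^*)$, and suppose that $\pi(V)>\gamma^{1/3}$. Define
\[\Phi_i=\sum_\sigma Q_i(\sigma)\left(\frac{\e_V\widetilde P_i(\sigma|y)(\lambda)}{Q_i(\sigma)}\right)^d,\]
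so that $\Phi_0=1$. Stopping can only decrease the ratio in parentheses. Let $x$ be its value after stopping.

At a locked state, drawing $(a,b)$ changes $x$ to $x+(-1)^bw$, where $w=\lambda_\ell\varepsilon\e_V[P_i\chi_a]/Q_i$. We have $|w|\le\varepsilon x\le x/d$, and \eqref{eq:parseval} gives $\e_ad^2w^2\le4\gamma^{2/3}$. At a plain state the ratio is unchanged. The ratio at a state at time $i+1$ is an average of these updated ratios, weighted by the probabilities of the incoming transitions under $Q$. By convexity, \eqref{eq:moment} and $x^{d-2}\le1+x^d$,
\[\Phi_{i+1}+1\le(1+4\gamma^{2/3})(\Phi_i+1).\]
Thus $\Phi_{i^*}\le2$. But the term of $\sigma^*$ alone exceeds $2^{d-2M}$, a contradiction.

It follows that for pairs that are not rare,
\begin{equation}\label{eq:Z}
\pi(Z_{i,\sigma})\le\gamma+2^{D+1}\gamma^{1/3}\le\gamma^{1/4}.
\end{equation}
For every $\lambda$, the probability of being stopped, integrated against $\pi$, is therefore at most
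\begin{equation}\label{eq:stop}
4L(\gamma^{1/4}+2^{-M})\le8L\gamma^{1/4}.
\end{equation}

\paragraph{The coefficients are small} For $J\subseteq I$ define
\[F_{i,J}(\sigma|y)=\frac{P_i(\sigma|y)_J}{\theta_0^{|J|}Q_i(\sigma)},\]
and define $\widetilde F_{i,J}$ from $\widetilde P_i$ in the same way. Both are bounded in absolute value by $C=4(2/\theta_0)^{D+1}=N^{O(D)}$.

Fix a pair $(i^*,\sigma^*)$ that is not rare, a set $J^*$, and a sign. Let $V$ be the set of $y$ with $\pm F_{i^*,J^*}(\sigma^*|y)>2$. We claim that $\pi(V)\le\gamma^{1/8}$. Suppose otherwise, and define
\[g_{i,J,\xi}(\sigma)=\e\nolimits_V[F_{i,J}(\sigma|y)\xi(y)],\qquad\Psi_i=\sum_\sigma Q_i(\sigma)\sum_{J\subseteq I}\sum_{\xi\in\Xi}g_{i,J,\xi}(\sigma)^d.\]
Define $\widetilde\Psi_i$ from $\widetilde F$ in the same way. With $A=2^{|I|}|\Xi|$ we have $\widetilde\Psi_0\le A$.

At a rare pair, stopping sets each $g$ to zero. At any other pair, \eqref{eq:Z} shows that it changes each $g$ by at most $\nu=C\gamma^{1/8}$. Hence
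\[\Psi_i\le(1+\nu)^d(\widetilde\Psi_i+A).\]

At a locked state, drawing $(a,b)$ multiplies $P_i$ by $1+\lambda_\ell\varepsilon(-1)^b\chi_a$, relative to $Q$. The coefficient of $J$ in $\lambda_\ell P_i$ is $(P_i)_J+(P_i)_{J\setminus\{\ell\}}$ if $\ell\in J$, and is zero otherwise. So $g_{i,J,\xi}$ changes to $g_{i,J,\xi}+(-1)^bw$, where $w=0$ if $\ell\notin J$, and otherwise
\[w=\varepsilon(g'+\theta_0^{-1}g''),\qquad g'=g_{i,J,\xi\chi_a},\qquad g''=g_{i,J\setminus\{\ell\},\xi\chi_a}.\]
By the choice of $\varepsilon$ we have $2d|w|\le(|g'|+|g''|)/8$. This has two consequences. By \eqref{eq:parseval},
\[\e_ad^2w^2\le C^2\gamma^{7/8}\le\nu^2.\]
Also $(2dw)^d\le4^{-d}\big((g')^d+(g'')^d\big)$. Multiplication by $\chi_a$ permutes $\Xi$, so for each $a$ the sum of $(2dw)^d$ over $J$ and $\xi$ is at most $4^{-d}\sum_{J,\xi}g_{i,J,\xi}^d$.

Convexity and \eqref{eq:moment} now give
\[\widetilde\Psi_{i+1}\le(1+\nu^2+4^{-d})(\Psi_i+A).\]
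Since $L(d\nu+\nu^2+4^{-d})\le1$, we get $\Psi_{i^*}=O(LA)\le2^{2M}$. But the term with $\sigma^*$, $J^*$ and $\xi=1$ exceeds $2^{d-2M}=2^{4M}$. This contradiction proves the claim.

\paragraph{Bounding the defect} Fix $(i,\sigma)$. Outside a set of $y$ of measure at most $2^{D+2}\gamma^{1/8}$, all the $|F_{i,J}|$ are at most $2$; for rare pairs they are zero. For such $y$,
\[\|P_i(\sigma|y)\|\le2\big((1+\theta_0/\theta)^{D+1}-1\big)Q_i(\sigma)\le N^{-2}Q_i(\sigma),\]
and so $\df_{N^{-2}}(P_i(\sigma|y))\le Q_i(\sigma)-P_i(\sigma|y)(\zero)$. Summed over $\sigma$ and integrated against $\pi$, this difference is at most the stopping probability \eqref{eq:stop}. For the remaining $y$, the defect is at most $N^{O(D)}Q_i(\sigma)$ by \cref{lem:flat}(a).

Finally, $X=\sum_iP_i+X'$, where $X'\ge0$ counts the visits made from the moment of stopping onward. For each $\lambda$, its sum over $\sigma$ integrated against $\pi$ is at most $8L^2\gamma^{1/4}$. The lemma follows from \cref{lem:flat}(a).
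\end{proof}

\section{The Classical Lower Bound}\label{sec:lower}

Fix a classical algorithm with $K$ bits and, without loss of generality, exactly $W=K^D$ samples. The entries appearing in the samples are independent of $\Theta$. We fix their sequence so as to maximize the probability of outputting $\beta$. The secret remains random, and is not conditioned on being regular.

\subsection{The Monitored Chain}

We extend the algorithm to a Markov chain with states $\sigma=(\tau,v,U,c)$. Here $\tau$ is the number of samples read, $v$ is the memory, $U$ is a set of \emph{open} nodes in layers $1,\ldots,D$, and $c\in\{0,\ldots,D\}$ is a \emph{pointer}. All other nodes are \emph{closed}. Initially $\tau=0$, $U=\emptyset$ and $c=D$. A state is \emph{terminal} if $\tau=W$, or if $K+1$ nodes of one layer are open. In the second case we say that the layer \emph{overflows}.

For $t\in[D]$, let $\view_t(\sigma,\Theta)$ consist of the blocks $B_1,\ldots,B_{t-1}$, together with the keys and messages of all open nodes in layers $t-1$ and above. Let $\alpha_t=2^{-tr^4}$. From a nonterminal state the chain moves as follows.
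\begin{itemize}
\item If $c=t\ge1$, it performs a \emph{check of level $t$}. A pair $(u,\kappa)$ is a \emph{candidate} if $u$ is a closed node in layer $t$ or above, and
\[\Pr\big[k_u=\kappa\ \big|\ \text{the chain visits }\sigma,\text{ and }\view_t(\sigma,\Theta)\text{ has its present value}\big]>\alpha_t.\]
There are no candidates if the condition has probability zero. If no candidate has $k_u=\kappa$, the check \emph{passes} and $c$ becomes $t-1$. Otherwise the chain opens the node of the first correct candidate, in a fixed order. If that node is in layer $\ell$, then $c$ becomes $\min\{\ell+1,D\}$.
\item If $c=0$, it reads a sample, updates $v$ as the algorithm does, and increments $\tau$. Let $\ell$ be the largest integer in $\{0,\ldots,D-1\}$ such that $K^\ell$ divides the new $\tau$. The chain closes all nodes in layers at most $\ell$, and sets $c=\ell+1$.
\end{itemize}
Each step increases $(\tau,|U|,-c)$ in lexicographic order. So no state is visited twice, and the candidates are well defined by induction in this order. We write $p(\sigma,\Theta)$ for the probability that the secret is $\Theta$ and the chain visits $\sigma$. Unless a layer overflows, the chain ends with the final memory of the algorithm.

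A check of level $t$ has at most $DN/\alpha_t$ candidates. A run visits at most $(W+1)(DK+2)(D+1)\le L$ states, and there are at most $2^M$ states in all.

\paragraph{Switches} For $\lambda\in\{0,1\}^{\{0,\ldots,D\}}$ we define a variant of the chain. Whenever it reads a sample from a \emph{closed} node in a layer $\ell$ with $\lambda_\ell=0$, the bit $b$ is replaced by a uniform bit. The original chain has $\lambda=\one$. All variants use the candidate lists of the original chain, which are fixed functions of the state and the view.

\paragraph{Windows} For $0\le t\le D$, a \emph{window of scale $t$} runs from the first state with $\tau=mK^t$ to the first state with $\tau=(m+1)K^t$, for an integer $m$. A run may terminate earlier. Its first state, called the \emph{entrance}, has no open nodes in layers at most $t$, and has pointer at least $\min\{t+1,D\}$.

Before the window ends, no node in layer $t$ or above is closed again. So at most $DK+1$ such nodes are opened in it. The pointer rises above $t$ inside the window only after one of these openings. Consequently,
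\begin{equation}\label{eq:checks}
\text{a window of scale $t$ contains at most $D(DK+2)$ checks of level greater than $t$.}
\end{equation}

For a window $w$, let $p_w(\sigma,\Theta)$ be the probability, in the original chain, that the secret is $\Theta$ and the entrance is $\sigma$. Let $G_w(\sigma,\sigma'|\Theta)$ be the probability that the chain, started at $\sigma$ and halted at the end of $w$, visits $\sigma'$. This is a function of $\lambda$. For any quantity $X(\sigma,\sigma'|\Theta)$ put
\[\avg_w[X]=\sum_{\Theta,\sigma}p_w(\sigma,\Theta)\sum_{\sigma'}X(\sigma,\sigma'|\Theta).\]

\subsection{Replacing Closed Samples by Noise}

Fix $t\in[D]$, and call a state \emph{high} if its pointer is at least $t$. Set $\lambda_0=\cdots=\lambda_{t-2}=1$ and $\lambda_{t-1}=0$. For a nonterminal high state $\sigma_0$, let $E(\sigma_0,\sigma'|\Theta)$ be the probability that the chain goes from $\sigma_0$ to $\sigma'\ne\sigma_0$ with no high state in between. We regard it as a function of $\lambda_t,\ldots,\lambda_D$.

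\begin{lemma}\label{lem:segment}
Summing over the nonterminal high states $\sigma_0$,
\[\sum_{\Theta,\sigma_0}p(\sigma_0,\Theta)\sum_{\sigma'}\df_{N^{-2}}\big(E(\sigma_0,\sigma'|\Theta)\big)\le N^{O(D)}\eta.\]
\end{lemma}
\begin{proof}
Unless $\sigma_0$ performs a check of level $t$ that passes, the next state is high. In that case $E$ does not depend on $\lambda$ and has no defect.

So fix $\sigma_0$ with pointer $t$, and a value $\omega$ of its view that occurs with positive probability. Let $Y$ be the set of secrets with this view. Let $\pi$ be the distribution of $\Theta$ conditioned on visiting $\sigma_0$ with view $\omega$, restricted to the secrets for which the check passes. We do not renormalize after this restriction. For every closed node $u$ in layer $t$ or above, and every $\kappa$,
\begin{equation}\label{eq:light}
\pi(k_u=\kappa)\le\alpha_t\le\gamma.
\end{equation}
Indeed, the left side is zero for candidates, and is at most $\alpha_t$ for all other pairs.

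Run the chain from the successor of $\sigma_0$ until it reaches a high or terminal state. Before it halts, the open nodes in layers $t-1$ and above stay the same, since any change to them produces a high state. We verify the hypotheses of \cref{lem:lock}.
\begin{itemize}
\item A sample from a layer at most $t-2$, or from an open node, has a distribution determined by $\omega$. A sample from a closed node of layer $t-1$ is noise. These steps are plain.
\item A sample from a closed node in a layer $\ell\ge t$ is a locked step, by \eqref{eq:light}.
\item At a check of level $\ell<t$, the view is determined by the state and $\omega$, and so are the candidates. Let the exceptional set consist of the secrets for which some candidate in layer $t$ or above is correct. By \eqref{eq:light}, its measure is at most $DN\alpha_t/\alpha_\ell\le\gamma$. Outside this set the outcome depends only on keys in layers below $t$, which $\omega$ determines. So the step is plain.
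\end{itemize}
For $\Xi$ take all characters of the vector of keys and message bits. This vector has at most $(D+1)N(n+NR)\le M$ bits.

Now apply \cref{lem:lock}, and sum over $\sigma_0$ and $\omega$ with their probabilities. These probabilities add up to at most $L$.
\end{proof}

The next lemma is the induction over time scales.

\begin{lemma}\label{lem:window}
Let $0\le t<D$, and let $w$ be a window of scale $t$. Set $\lambda_0=\cdots=\lambda_{t-1}=1$, and regard $G_w$ as a function of $\lambda_t,\ldots,\lambda_D$. Then
\[\avg_w[\df_1(G_w)]\le2^{-r^4/20}.\]
\end{lemma}
\begin{proof}
Let $\eta_t$ be the maximum of the left side over the windows of scale $t$. A window of scale $0$ contains one sample. Its probabilities have the form $x+\lambda_\ell x'$ with $|x'|\le\varepsilon x$, so they are $1$-flat and $\eta_0=0$. We will prove that
\begin{equation}\label{eq:rec}
\eta_t\le N^{O(D)}(\eta_{t-1}+\eta).
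\end{equation}
This gives $\eta_t\le N^{O(D^2)}\eta\le2^{-r^4/20}$.

For a window $w$ of scale $t-1$, let $G_w^0$ and $G_w^1$ be the restrictions of $G_w$ to $\lambda_{t-1}=0$ and $\lambda_{t-1}=1$. Both are functions of $\lambda=(\lambda_t,\ldots,\lambda_D)$.

\paragraph{Step 1: layer $t-1$ switched off} The entrance of $w$ and its end are high states. Cut each path at its high states. This writes $G_w^0(\sigma,\sigma'|\Theta)$ as a sum of products of entries of $E$. By \eqref{eq:checks}, each nonzero product has at most $D(DK+2)\le\sqrt N$ factors.

Call a factor \emph{good} if it is $2N^{-2}$-flat, and \emph{bad} otherwise. By \cref{lem:flat}(b), the sum of the products with only good factors is $\theta$-flat. Let $B(\sigma,\sigma'|\Theta)$ be the sum of the other products. By \cref{lem:flat}(a),
\[\df_\theta(G_w^0)\le N^{O(D)}\sum_\lambda B(\lambda).\]

Fix $\lambda$, and let $h(\sigma_0,\Theta)$ be the sum of the bad entries $E(\sigma_0,\cdot\,|\Theta)$, evaluated at $\lambda$. We have $h\le L$. By \cref{lem:flat}(d) and \cref{lem:segment},
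\[\sum_{\Theta,\sigma_0}p(\sigma_0,\Theta)h(\sigma_0,\Theta)\le N^{O(D)}\eta.\]
A run visits at most $L$ states after a bad factor. So, summing over the high states $\sigma_0$ at which a factor can start,
\begin{align*}
\sum_{\sigma'}B(\sigma,\sigma'|\Theta)(\lambda)&\le L\sum_{\sigma_0}G_w^0(\sigma,\sigma_0|\Theta)(\lambda)\,h(\sigma_0,\Theta)\\
&\le L\sum_{\sigma_0}\Big(2G_w(\sigma,\sigma_0|\Theta)(\one)+\df_1\big(G_w(\sigma,\sigma_0|\Theta)\big)\Big)h(\sigma_0,\Theta),
\end{align*}
where the second line uses \cref{lem:flat}(c). Now average with the weights $p_w$. Since
\[\sum_\sigma p_w(\sigma,\Theta)G_w(\sigma,\sigma_0|\Theta)(\one)\le p(\sigma_0,\Theta),\]
we obtain $\avg_w[B(\lambda)]\le N^{O(D)}\eta+L^2\eta_{t-1}$. Therefore
\[\avg_w[\df_\theta(G_w^0)]\le N^{O(D)}(\eta_{t-1}+\eta).\]

\paragraph{Step 2: layer $t-1$ switched on} By \cref{lem:flat}(e), Step 1 and the definition of $\eta_{t-1}$,
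\begin{equation}\label{eq:on}
\avg_w[\df_{3\theta}(G_w^1)]\le N^{O(D)}(\eta_{t-1}+\eta).
\end{equation}
Thus, in the remaining switches, the flatness parameter has improved from $1$ to $3\theta$.

\paragraph{Step 3: joining $K$ windows} A window $w^*$ of scale $t$ consists of windows $w_1,\ldots,w_K$ of scale $t-1$. Cutting paths at their entrances writes $G_{w^*}$ as a sum of products of at most $K$ entries of the kernels $G_{w_i}^1$. This time call a factor good if it is $6\theta$-flat. Since $(1+6\theta)^K\le2$, every sum of products with only good factors is $1$-flat. Let $B$ again be the sum of the other products.

Let $\Gamma_i(\sigma,\sigma_i|\Theta)$ be the sum of the products of good factors that lead from $\sigma$ to an entrance $\sigma_i$ of $w_i$. It is $1$-flat, so \cref{lem:flat}(c) gives $\Gamma_i(\lambda)\le2\Gamma_i(\one)$. Hence
\[\sum_\sigma p_{w^*}(\sigma,\Theta)\Gamma_i(\sigma,\sigma_i|\Theta)(\lambda)\le2p_{w_i}(\sigma_i,\Theta).\]
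By \cref{lem:flat}(d), a bad factor is at most $N\,\df_{3\theta}(G_{w_i}^1)$. Grouping the products by their first bad factor gives, for every $\lambda$,
\[\avg_{w^*}[B(\lambda)]\le2LN\sum_{i=1}^K\avg_{w_i}[\df_{3\theta}(G_{w_i}^1)].\]
Finally $\df_1(G_{w^*})\le N^{O(D)}\sum_\lambda B(\lambda)$. Together with \eqref{eq:on}, this proves \eqref{eq:rec}.
\end{proof}

For $t\in[D]$, let $\lambda^{(t)}$ be the setting that is $1$ on layers at most $t-2$, and $0$ on layers $t-1$ and above.

\begin{corollary}\label{cor:compare}
Let $w$ be a window of scale $t\in[D]$. Let $\mathcal E(\Theta)$ be a set of terminal states for each $\Theta$, and let $1_{\mathcal E}$ indicate that $\sigma'\in\mathcal E(\Theta)$. Then
\[\avg_w[1_{\mathcal E}\,G_w(\one)]\le(1+2\theta)^K\avg_w[1_{\mathcal E}\,G_w(\lambda^{(t)})]+3K\cdot2^{-r^4/20}.\]
\end{corollary}
\begin{proof}
Cut paths at the entrances of the $K$ windows of scale $t-1$, and regard each factor as a function of $\lambda_{t-1},\ldots,\lambda_D$. A $2$-flat factor $\varphi$ satisfies $\varphi(\one)\le(1+2\theta)\varphi(\zero)$ by \cref{lem:flat}(c). By \cref{lem:flat}(d) and \cref{lem:window}, the original chain uses a factor that is not $2$-flat with probability at most $3K\cdot2^{-r^4/20}$.
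\end{proof}

\subsection{Few Nodes Are Opened}

Consider decision trees that access a random block $B_t$ in two ways. A \emph{read} returns the whole message of a node in layer $t-1$. A \emph{test} asks whether $k_u=\kappa$, for a node $u$ in layer $t$ and a chosen $\kappa$. The following direct product bound is proved in Appendix~\ref{app:periods}.

\begin{lemma}\label{lem:periods}
Let $m\ge1$. A decision tree with at most $K(K+1)$ reads and $2^{2r^5}$ tests makes successful tests on $m$ or more distinct nodes with probability at most $2^{-mn/4}$.
\end{lemma}

\begin{lemma}\label{lem:overflow}
In the original chain, the probability that some layer overflows is $o(1)$. In the variant $\lambda^{(D)}$, the probability that a node of layer $D$ is ever opened is at most $2^{-n/4}$.
\end{lemma}
\begin{proof}
Fix $t\in[D]$ and a window $w$ of scale $t$. We bound the probability that layer $t$ overflows in $w$. By \cref{cor:compare} it suffices to bound this probability when the window is run with $\lambda^{(t)}$.

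Since $p_w(\sigma,\Theta)\le\Pr[\Theta]$, we may take a union bound over the entrance $\sigma$, and for each $\sigma$ draw $\Theta$ from its original distribution. The number of entrances is at most
\[2^K(N+1)^{DK}(D+1)\le2^{r^3K}.\]
We also take a union bound over the outcomes of the checks of level greater than $t$. Each such check passes or opens a node above layer $t$. By \eqref{eq:checks}, the number of sequences of outcomes is at most
\[(DN+1)^{D(DK+2)}\le2^{r^3K}.\]
For each sequence, consider the chain that takes these outcomes from the sequence, and halts if an outcome is illegal. Every actual run is a run of one of these chains, with the same random choices.

Fix the entrance, the sequence, all components of $\Theta$ other than $B_t$, and the random choices of the chain. These choices are the vectors $a$, the noise and the coins of the algorithm. What remains is a decision tree on $B_t$, as follows.
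\begin{itemize}
\item When a node of layer $t-1$ is opened, the tree reads its message. This happens at most $K+1$ times in each of the $K$ windows of scale $t-1$.
\item At a check of level at most $t$, the tree tests all candidates in layer $t$. The candidates in other layers concern fixed keys. In total there are at most $L\cdot DN/\alpha_D\le2^{2r^5}$ tests.
\end{itemize}
At the entrance no node of layer $t-1$ or $t$ is open. So the tree always knows the keys and messages of all open nodes. It also knows $B_1,\ldots,B_{t-1}$, and therefore knows the views and candidates of levels at most $t$. It can generate every sample: a sample comes from a layer at most $t-2$, or comes from an open node, or is noise.

An overflow of layer $t$ requires successful tests on $K+1$ nodes. By \cref{lem:periods} and \cref{cor:compare}, the probability that layer $t$ overflows in $w$ in the original chain is at most
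\[(1+2\theta)^K\cdot2^{2r^3K}\cdot2^{-nK/4}+3K\cdot2^{-r^4/20}.\]
There are at most $DW=2^{O(r^2)}$ choices of $t$ and $w$, so the first statement follows.

For the second statement take $t=D$. There is one window and one entrance, and there are no checks of level greater than $D$. No union bound is needed, and \cref{lem:periods} applies with $m=1$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}, part 2]
Consider the variant $\lambda^{(D)}$. As long as no node of layer $D$ is open, neither the samples nor the views nor the outcomes of the checks depend on $\beta$. So every path that opens no such node has the same probability for both values of $\beta$. By \cref{lem:overflow}, this variant reaches $\tau=W$ with output $\beta$ with probability at most $1/2+2^{-n/4}$.

Apply \cref{cor:compare} to the window of scale $D$, and add the probability of an overflow in the original chain. The algorithm outputs $\beta$ with probability at most
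\[(1+2\theta)^K\Big(\frac12+2^{-n/4}\Big)+3K\cdot2^{-r^4/20}+o(1)=\frac12+o(1).\]
A random secret is regular with probability $1-o(1)$. An algorithm distinguishing $\mathcal X$ and $\mathcal Y$ with error $1/3$ would therefore succeed with probability at least $2/3-o(1)$, which is impossible.
\end{proof}

\begin{thebibliography}{GKK{$^+$}08}

\bibitem[BC82]{BC82}
A.~Borodin and S.~Cook.
A time-space tradeoff for sorting on a general sequential model of computation.
\emph{SIAM Journal on Computing}, 11(2), 1982.

\bibitem[BDJ26]{BDJ26}
A.~Bouland, M.~Ding, and S.~Jain.
Exponential quantum space advantage in random data streams.
arXiv:2610.03645, 2026.

\bibitem[BV97]{BV97}
E.~Bernstein and U.~Vazirani.
Quantum complexity theory.
\emph{SIAM Journal on Computing}, 26(5), 1997.

\bibitem[Cam19]{Cam19}
E.~Campbell.
Random compiler for fast Hamiltonian simulation.
\emph{Physical Review Letters}, 123, 2019.

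\bibitem[DNW05]{DNW05}
C.~Dwork, M.~Naor, and H.~Wee.
Pebbling and proofs of work.
In \emph{CRYPTO}, 2005.

\bibitem[GKK{$^+$}08]{GKK08}
D.~Gavinsky, J.~Kempe, I.~Kerenidis, R.~Raz, and R.~de Wolf.
Exponential separation for one-way quantum communication complexity, with applications to cryptography.
\emph{SIAM Journal on Computing}, 38(5), 2008.

\bibitem[GKLR21]{GKLR21}
S.~Garg, P.~K. Kothari, P.~Liu, and R.~Raz.
Memory-sample lower bounds for learning parity with noise.
In \emph{RANDOM}, 2021. arXiv:2107.02320.

\bibitem[GPW20]{GPW20}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Query-to-communication lifting for BPP.
\emph{SIAM Journal on Computing}, 49(4), 2020.

\bibitem[GRT18]{GRT18}
S.~Garg, R.~Raz, and A.~Tal.
Extractor-based time-space lower bounds for learning.
In \emph{STOC}, 2018.

\bibitem[GRZ21]{GRZ21}
U.~Girish, R.~Raz, and W.~Zhan.
Quantum logspace algorithm for powering matrices with bounded norm.
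In \emph{ICALP}, 2021.

\bibitem[LeG06]{LeG06}
F.~Le Gall.
Exponential separation of quantum and classical online space complexity.
In \emph{SPAA}, 2006.

\bibitem[LRZ23]{LRZ23}
Q.~Liu, R.~Raz, and W.~Zhan.
Memory-sample lower bounds for learning with classical-quantum hybrid memory.
In \emph{STOC}, 2023. arXiv:2303.00209.

\bibitem[LT82]{LT82}
T.~Lengauer and R.~E. Tarjan.
Asymptotically tight bounds on time-space trade-offs in a pebble game.
\emph{Journal of the ACM}, 29(4), 1982.

\bibitem[MM25]{MM25}
G.~Malavolta and T.~Mour.
How to verify that a small device is quantum, unconditionally.
arXiv:2505.23978, 2025.

\bibitem[Raz16]{Raz16}
R.~Raz.
Fast learning requires good memory: A time-space lower bound for parity learning.
In \emph{FOCS}, 2016.

\bibitem[Raz17]{Raz17}
R.~Raz.
A time-space lower bound for a large class of learning problems.
In \emph{FOCS}, 2017.

\bibitem[Sha14]{Sha14}
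O.~Shamir.
Fundamental limits of online and distributed algorithms for statistical learning and estimation.
In \emph{NIPS}, 2014.

\bibitem[Sim97]{Sim97}
D.~R. Simon.
On the power of quantum computation.
\emph{SIAM Journal on Computing}, 26(5), 1997.

\bibitem[SVW16]{SVW16}
J.~Steinhardt, G.~Valiant, and S.~Wager.
Memory, communication, and statistical queries.
In \emph{COLT}, 2016.

\bibitem[Vor26]{Vor26}
N.~Voronova.
Four ways to stream: Exponential separations from random order and quantum memory.
arXiv:2610.06727, 2026.

\bibitem[ZZN{$^+$}26]{ZZN26}
H.~Zhao, A.~Zlokapa, H.~Neven, R.~Babbush, J.~Preskill, J.~R. McClean, and H.-Y. Huang.
Exponential quantum advantage in processing massive classical data.
arXiv:2604.07639, 2026.

\end{thebibliography}

\appendix

\section{Proof of \cref{lem:periods}}\label{app:periods}

Let $q=K(K+1)$ and $q'=2^{2r^5}$. We may assume that the tree reads no message twice. We omit the layer $t$ from the notation.

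Fix a set $\mathcal J$ of $m$ nodes of layer $t$, and condition on the periods and functions of all the other nodes. For $j\in\mathcal J$ and $\rho\in[R]$, generate $f_{j,\rho}$ during the run, from a uniform table $g_{j,\rho}:\F_2^r\to\F_2$ that is independent of the periods. When message $i$ is read, set
\[f_{j,\rho}(i)=\begin{cases}f_{j,\rho}(i+s_{j,\rho})&\text{if message $i+s_{j,\rho}$ was read earlier,}\\ g_{j,\rho}(i)&\text{otherwise.}\end{cases}\]
This gives the correct joint distribution of the periods and the run. Now fix the tables. The run is determined by the tuple $s=(s_{j,\rho})_{j\in\mathcal J,\rho\in[R]}$, which is uniform among $N^{Rm}$ possibilities.

Suppose that on $s$ the tree makes a successful test on every node of $\mathcal J$. Record the following data.
\begin{itemize}
\item For each $j\in\mathcal J$, the position of the first successful test on $j$. There are at most $q'$ possibilities.
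\item For each $(j,\rho)$, the positions of the first completed pair of reads whose indices differ by $s_{j,\rho}$, or a symbol saying that there is no such pair. There are at most $\binom q2+1\le q^2$ possibilities.
\end{itemize}

The record determines $s$, because it lets us replay the run. Until the second read of the recorded pair, the values of $f_{j,\rho}$ are those of $g_{j,\rho}$. At that read we learn $s_{j,\rho}$, and can compute this and all later values. Tests on $j$ fail until the recorded position. At that position we learn the whole key of $j$, and can answer all later tests. By the end we have learned every key in $\mathcal J$.

Hence at most $(q'q^{2R})^m$ tuples lead to success on all of $\mathcal J$. There are at most $N^m$ choices of $\mathcal J$, and $q^2\le4\sqrt N$. The probability in the lemma is therefore at most
\[\Big(Nq'(q^2/N)^R\Big)^m\le\Big(2^{r+4r^5-n/2}\Big)^m\le2^{-mn/4}.\]
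This proves \cref{lem:periods}.\qed

\end{document}
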